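\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\newtheorem{ques}[thm]{Question}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}

\title[Non-contractible Hamiltonian groups]{Family curve counts and non-contractible Hamiltonian groups of minimal surfaces}
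\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a vanishing theorem for fiberwise genus zero Gromov-Witten invariants of symplectic bundles over spheres of even dimension at least four. In an argument resembling the one by which J.~Lin obtained non-symplectic loops from ADE singularities, we compare it with the curve count of families that resolve a cyclic quotient singularity. There are three applications. First, for every $j\geq 1$ we give simply-connected projective surfaces with ample canonical class such that $\pi_{2j}(\Ham)$ has infinite rank for the Fubini-Study form. So the Hamiltonian group of a minimal surface of general type need not be contractible, or even of finite type. Second, on minimal 4-manifolds that are not rational or ruled, we show that Kronheimer's higher dimensional spheres of symplectic forms do not come from the diffeomorphism group. Third, we obtain simply-connected projective manifolds of every complex dimension at least four for which $\pi_{2j}(\Ham)$ has infinite rank.
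\end{abstract}

\maketitle

\section{Introduction}

Counting holomorphic curves or monopoles in a family of 4-manifolds is one of the few ways to detect homotopy in diffeomorphism and symplectomorphism groups. Kronheimer \cite{Kro} used such counts to find essential spheres of symplectic forms, and L\^e-Ono \cite{LO} and Buse \cite{Buse} developed the Gromov-Witten version. Lin \cite{Lin} showed that when a family is glued from a fiberwise resolved ADE singularity and a product, its Seiberg-Witten invariant is obtained from that of the fiber by a local computation at the exceptional curves. Comparing the answer with Taubes' vanishing theorem, he proved that many loops of diffeomorphisms are not symplectic.

In this paper we use a similar comparison on a different problem, namely the higher homotopy groups of the symplectomorphism group of a minimal 4-manifold. This requires a new vanishing theorem (Theorem \ref{thm: vanishing}). We begin with the applications, which are easier to state.

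\subsection{Minimal surfaces with infinite type Hamiltonian groups}
For a closed symplectic manifold, the groups $\Ham$ and $\Symp$ have the same homotopy groups in degrees at least $2$. On a closed surface of positive genus, $\Ham$ is contractible. In dimension four, nontrivial homotopy groups of $\Ham$ are known for rational and ruled manifolds \cite{Gro,AM} and for blow-ups \cite{Ked,McD08}. Du \cite{Du} found infinitely generated higher homotopy groups for certain blow-ups of tori, $K3$ surfaces and Enriques surfaces. All these manifolds contain symplectic spheres of positive Chern number. For the remaining 4-manifolds, the known results concern $\pi_0(\Symp)$; see \cite{Sei08,SS,Smi,ME}. To our knowledge, both parts of the following question have been open.

\begin{ques}\label{ques}
Let $(X,\omega)$ be a closed minimal symplectic 4-manifold which is not rational or ruled. Is $\Ham(X,\omega)$ contractible? Are its homotopy groups at least finitely generated?
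\end{ques}

For $m\geq 3$ and $d\geq 2$, let $X_{m,d}\subset \CP^{m+1}$ be the locus where a generic $2\times m$ matrix of homogeneous polynomials of degree $d$ has rank one. This is a smooth simply-connected surface with ample canonical class (Lemma \ref{lem: basic}). For example, $X_{3,2}$ is a surface of degree $12$ in $\CP^4$.

\begin{introthm}\label{thm: determinantal}
Let $\omega$ be the Fubini-Study form on $X_{m,d}$. Then the kernel of
\[
\pi_{2m-4}(\Ham(X_{m,d},\omega))\rightarrow \pi_{2m-4}(\Diff(X_{m,d}))
\]
contains a free abelian group of infinite rank.
\end{introthm}

So both parts of Question \ref{ques} have a negative answer, and finite generation can fail in any prescribed positive even degree.

\begin{introcor}\label{cor: homology}
The space $H_{l(2m-4)}(\Ham(X_{m,d},\omega);\Q)$ is infinite dimensional for every $l\geq 1$. Hence $\Ham(X_{m,d},\omega)$ is not weakly equivalent to a CW-complex of finite type, nor to one of finite dimension.
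\end{introcor}

\subsection{Kronheimer's spheres of symplectic forms}
Let $\mathbb{S}_\omega$ be the space of symplectic forms isotopic to $\omega$. Moser's argument gives an exact sequence
\begin{equation}\label{eq: Moser}
\pi_{2m-3}(\Diff(X))\rightarrow \pi_{2m-3}(\mathbb{S}_\omega)\xrightarrow{\ \partial\ }\pi_{2m-4}(\Symp(X,\omega)).
\end{equation}
Kronheimer \cite{Kro} considered surfaces that acquire the singularity $\C^2/\Z_m$, where $\Z_m$ acts by scalars. The deformations of the minimal resolution are parametrized by a ball in $\C^{m-1}$, and the boundary of this ball gives an element of $\pi_{2m-3}(\mathbb{S}_\omega)$. Using family Seiberg-Witten invariants, he showed that this element is nontrivial when $b^+_2(X)$ is large enough. Thus one of the two outer groups in (\ref{eq: Moser}) is nonzero, but his invariant does not say which. This is a real ambiguity: the loops found in \cite{Lin}, and the spheres found by Lou-Zhang \cite{LZ} on the four-torus, do come from $\Diff(X)$.

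We decide this alternative. Theorem \ref{thm: independence} below shows that for $m\geq 3$, on a minimal manifold which is not rational or ruled, $\partial$ sends Kronheimer's sphere to an element of infinite order. Since the construction is local, we obtain the following.

\begin{introthm}\label{thm: sphere}
Let $(X,\omega')$ be a closed minimal symplectic 4-manifold which is not rational or ruled. Suppose it contains an embedded symplectic sphere of self-intersection $-m\leq -3$. Then there is a symplectic form $\omega$, deformation equivalent to $\omega'$, such that the kernel of $\pi_{2m-4}(\Ham(X,\omega))\to \pi_{2m-4}(\Diff(X))$ contains an element of infinite order.
\end{introthm}

For example, this applies to a section of the elliptic surface $E(m)$, for any $m\geq 3$.

\subsection{Higher dimensions}
The classes in Theorem \ref{thm: determinantal} survive in suitable products.

\begin{introthm}\label{thm: high}
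For every $j\geq 1$ and $n\geq 4$, there is a simply-connected projective manifold $M$ of complex dimension $n$, with ample canonical class, and a K\"ahler form $\omega$ on $M$, such that $\pi_{2j}(\Ham(M,\omega))$ has infinite rank.
\end{introthm}

\begin{rmk}
By Bustamante-Krannich-Kupers \cite{BKK}, the group $\pi_{2j}(\Diff(M))$ is finitely generated for these manifolds. Thus Theorem \ref{thm: high} shows that their finiteness theorem has no symplectic counterpart.
\end{rmk}

\subsection{Statement of the vanishing theorem}
The proof in \cite{Lin} has three steps. One builds a family over a sphere, one piece of which resolves a quotient singularity. One shows that the invariant of the family is localized at the exceptional curves, and is nonzero. Finally, one shows that the invariant would vanish if the family were symplectic.

Our argument for the singularity $\C^2/\Z_m$ has a similar outline. A relation among Kronheimer's classes in $\pi_{2m-4}(\Symp)$ produces a symplectic bundle over $S^{2m-2}$ with a nonzero count of exceptional curves. The difficulty is in the last step. These curves have \emph{positive} area, so Taubes' theorem says nothing about them. When the canonical class is torsion, one can get around this by charge conjugation, as in \cite{Smi,ME}, but that does not help in general type. We therefore count curves directly, in place of monopoles, and prove a vanishing theorem with no condition on the area.

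Call a closed symplectic manifold \emph{sphere-free} if it has a tame almost complex structure with no nonconstant holomorphic spheres. Let $k\geq 2$ and $B=(\CP^1)^k$. Consider a symplectic bundle $P\to B$ with fiber $F$ which is trivial outside a ball in $\C^k\subset B$. In other words, $P$ is pulled back from $S^{2k}$. The total space $P$ is symplectic, and every $a\in H^2(F;\R)$ has a canonical extension to $P$, which we also denote by $a$ (see Section \ref{section: vanishing}).

\begin{introthm}\label{thm: vanishing}
Suppose $F$ is sphere-free and $a\in H^2(F;\R)$ satisfies $a^2=0$ in $H^4(F;\R)$. Then for every nonzero class $A\in H_2(F)$ and every $c\in H^{\mathrm{even}}(P;\R)$, the genus zero Gromov-Witten invariant $\langle a,a,a\cup c\rangle_A$ of $P$ is zero.
\end{introthm}

The proof uses holomorphic sections over the last factor of $B$. Such sections were introduced by Seidel \cite{Sei97} and used in families by Savelyev \cite{Sav}. The idea of combining them with the splitting axiom to constrain fiberwise invariants is due to McDuff \cite{McD00,McD10}, who treats bundles over $S^2$.

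\subsection{Organization of the paper}
Section 2 lists the facts about Gromov-Witten invariants that we use, and Section 3 proves Theorem \ref{thm: vanishing}. Section 4 introduces the families attached to the singularity $\C^2/\Z_m$. Section 5 constructs infinitely many of them for the surface $X_{m,d}$. Section 6 proves that the resulting homotopy classes are linearly independent and deduces the other results stated above.

\section{Recollection of the genus zero Gromov-Witten theory}

Cohomology has real coefficients unless stated otherwise, and $H_2(-)$ denotes integral homology modulo torsion. Symplectic manifolds are connected.

\subsection{The Gromov-Witten invariants}
Let $(P,\Omega)$ be a closed symplectic manifold. For $A\in H_2(P)$ and $x_1,\dots,x_n\in H^*(P)$, we write $\langle x_1,\dots,x_n\rangle_A$ for the genus zero Gromov-Witten invariant. Define $x*_Ay\in H^*(P)$ by
\[
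\int_P (x*_Ay)\cup z=\langle x,y,z\rangle_A\quad\text{for all }z\in H^*(P).
\]
We use the following standard properties \cite{FO,LT}; see \cite{HS} for a recent construction. A holomorphic sphere is called \emph{regular} if its linearized Cauchy-Riemann operator is surjective.

\begin{enumerate}[(G1)]
\item The invariants depend only on the deformation class of $\Omega$, and can be computed with any tame almost complex structure $J$. One has $x*_0y=x\cup y$.
\item (Divisor axiom.) If $x\in H^2(P)$, $A\neq 0$ and $n\geq 1$, then $\langle x,x_1,\dots,x_n\rangle_A=x(A)\langle x_1,\dots,x_n\rangle_A$.
\item (Associativity.) For classes $x_1,\dots,x_4$ of even degree,
\[
\sum_{A'+A''=A}\langle x_1*_{A'}x_2,x_3,x_4\rangle_{A''}=\sum_{A'+A''=A}\langle x_1*_{A'}x_3,x_2,x_4\rangle_{A''}.
\]
\item (Locality.) Suppose each $x_l$ is represented by a closed form supported in an open set $O_l$. Let $\mathcal{U}$ be the set of $n$-pointed genus zero $J$-holomorphic stable maps in class $A$ whose $l$-th marked point lands in $O_l$ for all $l$. If every element of $\mathcal{U}$ is a regular embedding of a smooth sphere, then $\mathcal{U}$ is an oriented manifold and
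\[
\langle x_1,\dots,x_n\rangle_A=\int_{\mathcal U}\mathrm{ev}_1^*x_1\wedge\dots\wedge \mathrm{ev}_n^*x_n.
\]
In particular, the invariant is zero if $\mathcal{U}$ is empty.
\end{enumerate}

\subsection{Symplectic bundles and sphere-free manifolds}
A \emph{symplectic bundle} is a smooth bundle with closed fibers, together with fiberwise symplectic forms whose cohomology class is locally constant. By Moser's argument, this is the same as a bundle with structure group $\Symp(F)$. A symplectic bundle over $S^{j+1}$, with one fiber identified with $F$, is classified by its clutching function in $\pi_j(\Symp(F))$.

A product of sphere-free manifolds is sphere-free. In dimension four we have the following well-known consequence of Seiberg-Witten theory.

\begin{lem}\label{lem: sphere-free}
A closed minimal symplectic 4-manifold which is not rational or ruled is sphere-free.
\end{lem}
\begin{proof}
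For a generic tame $J$, a simple $J$-holomorphic sphere has $c_1\geq 1$ by the dimension formula. Such a sphere can be perturbed to a positively immersed symplectic sphere, and then smoothed to an embedded connected symplectic surface in the same class. By results of Taubes and Liu, a minimal symplectic 4-manifold containing such a surface with $c_1\geq 1$ is rational or ruled \cite[Section 1]{MS96}. Every nonconstant holomorphic sphere covers a simple one, so there are none.
\end{proof}

\section{A vanishing theorem for symplectic families}\label{section: vanishing}

Let $k\geq 2$ and write $B=B'\times \CP^1$, where $B'=(\CP^1)^{k-1}$. Let $D\subset \C^k\subset B$ be a smoothly embedded closed ball. Let $\pi:P\to B$ be a symplectic bundle with fiber $F$ and fiberwise forms $\omega_b$, with a symplectic trivialization
\[
P^{\mathrm{out}}:=\pi^{-1}(B\setminus \mathring D)\cong F\times (B\setminus \mathring D).
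\]
Let $i:F\to P$ be the inclusion of a fiber and let $i_!:H^*(F)\to H^{*+2k}(P)$ be the Gysin map.

\subsection{The total space}
By excision and the Thom isomorphism, $H^j(P,P^{\mathrm{out}})\cong H^{j-2k}(F)$. This has two consequences.
\begin{itemize}
\item The kernel of $H^*(P)\to H^*(P^{\mathrm{out}})$ is the image of $i_!$.
\item Since $2k\geq 4$, the map $H^2(P)\to H^2(P^{\mathrm{out}})$ is an isomorphism. So each $a\in H^2(F)$ has a unique extension to $P$ whose restriction to $P^{\mathrm{out}}$ is pulled back from $F$. This is the canonical extension.
\end{itemize}
In the same way, $H_2(P)=H_2(F)\oplus H_2(B)$. Classes in the first summand are called \emph{vertical}.

The class of $\omega_b$ extends to $P$. So Thurston's construction \cite[Chapter 6]{MS17} gives a closed 2-form $\tau$ on $P$ which restricts to $\omega_b$ on each fiber. Choose $\omega_b$-tame almost complex structures $J_b$ on the fibers, and a connection on $P$. Let $J$ be the almost complex structure which equals $J_b$ on vertical vectors and is lifted from $B$ on horizontal vectors. We call such a $J$ \emph{fibered}. The projection $\pi$ is $J$-holomorphic, and $\tau+K\pi^*\omega_B$ tames $J$ for large $K$, where $\omega_B$ is a K\"ahler form on $B$. All the forms obtained in this way are deformation equivalent, and we use them to define the invariants of $P$. By (G1), we may compute with any fibered $J$.

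\subsection{Proof of Theorem \ref{thm: vanishing}}
Let $J_F$ be a tame almost complex structure on $F$ with no nonconstant spheres. Choose a fibered $J$ which is the product of $J_F$ and the complex structure of $B$ on $P^{\mathrm{out}}$. Let $\epsilon\in H^2(P)$ be the pull-back of the positive generator of $H^2(\CP^1;\Z)$ from the last factor of $B$. Let $\sigma\in H_2(P)$ be the class of a sphere $\{x\}\times\{b'\}\times\CP^1\subset P^{\mathrm{out}}$, so that $\epsilon(\sigma)=1$. Put
\[
y=\epsilon\cup a\cup c .
\]

\begin{lem}\label{lem: vertical}
Let $A'$ be any vertical class, possibly zero.
\begin{enumerate}
\item $a*_{A'}a=i_!v_{A'}$ for some $v_{A'}\in H^*(F)$.
\item $\epsilon*_{A'}\epsilon=0$, and $\epsilon*_{A'}a=0$ if $A'\neq 0$.
\item $\langle z,\epsilon,y\rangle_{A'}=\langle z,a,y\rangle_{A'}=0$ for all $z\in H^*(P)$.
\end{enumerate}
\end{lem}
\begin{proof}
First let $A'\neq 0$. A stable map in class $A'$ lies in a fiber. By the choice of $J$, this fiber lies over $D$. If $i^*x=0$, then $x$ restricts to zero on $\pi^{-1}(D)$, so it is represented by a form supported away from $\pi^{-1}(D)$. By (G4), every invariant in class $A'$ with $x$ as an entry vanishes. Taking $x=\epsilon$ and $x=y$ proves (2) and (3). It also follows that $a*_{A'}a$ pairs trivially with $\ker i^*$. By Poincar\'e duality, it lies in the image of $i_!$.

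Now let $A'=0$. The class $a^2$ restricts to zero on $P^{\mathrm{out}}$, so $a^2=i_!v_0$. Hence $\epsilon\cup a^2=i_!(i^*\epsilon\cup v_0)=0$. Together with $\epsilon^2=0$, this gives $a\cup y=\epsilon\cup y=0$, and all three claims follow.
\end{proof}

\begin{lem}\label{lem: sections}
For $v\in H^*(F)$ and a vertical class $A'$, we have
\[
\langle i_!v,y\rangle_{\sigma+A'}=\begin{cases}\int_F v\cup i^*(a\cup c)&\text{if }A'=0,\\ 0&\text{if }A'\neq 0.\end{cases}
\]
\end{lem}
\begin{proof}
Since $k\geq 2$, there is an open ball $O\subset B'$ disjoint from the projection of $D$. Let $D_1,D_2\subset\CP^1$ be disjoint open disks. Represent $i_!v$ by the product of a form on $F$ with a top degree form of integral one, compactly supported in $O\times D_1$. Represent $\epsilon$ by a form compactly supported in $D_2$, so that $y$ is supported over $B'\times D_2$.

A stable map in class $\sigma+A'$ has constant projection to $B'$. If its first marked point lies over $O\times D_1$, then the map lies in $F\times\{b'\}\times\CP^1$ for some $b'\in O$, where $J$ is a product. Its projection to $F$ is then constant. So $A'=0$ and the image is a sphere $\{x\}\times\{b'\}\times\CP^1$, which is regular. The two marked points have different images, so the domain is smooth. Thus the set $\mathcal U$ in (G4) is empty if $A'\neq 0$. If $A'=0$, it is $F\times O\times D_1\times D_2$ with the complex orientation, and integrating gives the formula.
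\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: vanishing}]
We apply (G3) twice in the class $\sigma+A$, with $x_4=y$. Since $\pi$ is holomorphic, in every nonzero term one of $A',A''$ is vertical and the other is $\sigma$ plus a vertical class. In both applications, $x_2$ and $x_3$ belong to $\{\epsilon,a\}$. So the terms with $A''$ vertical vanish by Lemma \ref{lem: vertical}(3), and we only need to sum over vertical $A'$.

First take $(x_1,x_2,x_3)=(\epsilon,a,\epsilon)$. By Lemma \ref{lem: vertical}(2), the left side of (G3) is $\langle \epsilon\cup a,\epsilon,y\rangle_{\sigma+A}$ and the right side is zero. By (G2),
\begin{equation}\label{eq: first}
\langle \epsilon\cup a,y\rangle_{\sigma+A}=0 .
\end{equation}
Next take $(x_1,x_2,x_3)=(a,a,\epsilon)$. By Lemma \ref{lem: vertical}(2), the right side of (G3) is $\langle \epsilon\cup a,a,y\rangle_{\sigma+A}$. This vanishes by (G2) and (\ref{eq: first}). By Lemma \ref{lem: vertical}(1), (G2) and Lemma \ref{lem: sections}, the left side is
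\[
\sum_{A'}\langle i_!v_{A'},y\rangle_{\sigma+A-A'}=\int_F v_A\cup i^*(a\cup c)=\int_P(a*_Aa)\cup a\cup c=\langle a,a,a\cup c\rangle_A .
\]
Therefore $\langle a,a,a\cup c\rangle_A=0$.
\end{proof}

\section{Families of 4-manifolds constructed from cyclic quotient singularities}

From now on $m\geq 3$ and $k=m-1$. We write $\Delta$ for a closed ball in $\C^k$ centered at the origin. The following definition records the features of Kronheimer's families \cite{Kro} that we need.

\begin{defi}\label{defi: contraction}
A \emph{contraction family of type $m$} consists of a smooth bundle $\cX\to\Delta$ whose fibers $X_t$ are closed 4-manifolds, fiberwise almost complex structures $J_t$, fiberwise closed 2-forms $\omega_t$ and $\eta_t$ with constant cohomology classes, and an embedded sphere $C\subset X_0$. We require:
\begin{enumerate}[(i)]
\item Near $C$, the total space $\cX$ is a complex manifold, the projection is holomorphic, and the induced structure on the fibers is $J_t$. The sphere $C$ is holomorphic, with normal bundle $\cO(-1)^{\oplus m}$ in $\cX$.
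\item $\omega_t$ tames $J_t$ at every point of $\cX\setminus C$, and $\int_C\omega_0=0$.
\item $\omega_t+\delta\eta_t$ tames $J_t$ for all $t$ and all sufficiently small $\delta>0$.
\end{enumerate}
A \emph{marking} is a symplectomorphism from $(X_{t_0},\omega_{t_0})$ to a fixed $(X,\omega)$, for some $t_0\in\partial\Delta$.
\end{defi}

By (i), the sphere $C$ has self-intersection $-m$ in $X_0$. A marked contraction family determines three classes:
\begin{itemize}
\item the \emph{vanishing class} $e=[C]\in H_2(X)$, which satisfies $e\cdot e=-m$ and $\omega(e)=0$;
\item the \emph{auxiliary class} $\eta=[\eta_t]\in H^2(X)$;
\item the \emph{monodromy class} $\kappa\in\pi_{2m-4}(\Symp(X,\omega))$, which is the clutching function of the symplectic bundle $\cX|_{\partial\Delta}$.
\end{itemize}
Since $\cX|_{\partial\Delta}$ extends over $\Delta$ as a smooth bundle, $\kappa$ maps to zero in $\pi_{2m-4}(\Diff(X))$. In a smooth trivialization of $\cX$, the forms $\{\omega_t\}_{t\in\partial\Delta}$ are Kronheimer's sphere. The map $\partial$ in (\ref{eq: Moser}) sends this sphere to $\pm\kappa$.

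\begin{lem}\label{lem: regular}
Fix a smooth trivialization $\cX\cong X_0\times\Delta$ and a real linear automorphism $\rho$ of $\C^k$. Give $X_0\times\rho^{-1}(\Delta)$ the almost complex structure which equals $J_{\rho(b)}\oplus\sqrt{-1}$ over $b$. Then $C\times\{0\}$ is regular.
\end{lem}
\begin{proof}
Let $u:(S^2,j)\to X_0$ parametrize $C$, and let $D_u$ be its linearized operator in $X_0$. The linearized operator in the product is
\[
(\xi,v)\mapsto \Big(D_u\xi+\tfrac12(\partial_{\rho(v)}J_t)\circ du\circ j,\ \bar\partial v\Big),\qquad v:S^2\to\C^k.
\]
On the sphere, $\bar\partial$ is onto and its kernel consists of the constants. So it suffices to show that the map $w\mapsto[(\partial_wJ_t)\circ du\circ j]$ from $\C^k$ to $\operatorname{coker}D_u=H^1(C,TX_0|_C)$ is onto. Up to a nonzero constant, this is the Kodaira-Spencer map restricted to $C$. That map is the connecting homomorphism of
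\[
0\to TX_0|_C\to T\cX|_C\to\cO^{\oplus k}\to 0 .
\]
It is onto because $H^1(C,T\cX|_C)=0$ by (i).
\end{proof}

\begin{pro}\label{pro: from sphere}
Suppose a closed symplectic 4-manifold $(X,\omega')$ contains an embedded symplectic sphere $S$ with $S\cdot S=-m$. Then some form $\omega$ on $X$, deformation equivalent to $\omega'$, admits a marked contraction family of type $m$.
\end{pro}
\begin{proof}
\emph{The local model.} Let
\[
Z=\{(\ell,v_1,\dots,v_m)\in\CP^1\times(\C^2)^m\mid v_1,\dots,v_m\in\ell\}.
\]
This is the total space of $\cO(-1)^{\oplus m}$, with projection $p:Z\to\CP^1$ and zero section $C$. Write $v_l=(x_l,y_l)$ and define
\[
f:Z\to\C^{k},\qquad f=(y_1-x_2,\dots,y_{m-1}-x_m).
\]
On each fiber of $p$, the map $f$ is linear and onto. So $f$ is a submersion, and $Z_0=f^{-1}(0)$ is a line bundle of degree $-m$ over $C$. The map $Z\to\C^{2m}$ embeds $Z\setminus C$ and sends $Z_0$ to the cone over a rational normal curve.

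Let $r$, $\lambda$ and $\omega_Z=d\lambda$ be the pull-backs of the norm, the radial Liouville form and the standard symplectic form of $\C^{2m}$. On $Z_0\setminus C$, the form $\theta=\lambda/r^2$ satisfies $d\theta=p^*\mu$, where $\mu$ is a Fubini-Study area form on the rational normal curve. Put $\eta_Z=p^*\mu$ on $Z$. For $s>0$ the form $\omega_Z+s\eta_Z$ is K\"ahler, and it equals $d((r^2+s)\theta)$ on $Z_0\setminus C$.

\emph{The central fiber.} Choose $s$ so that $C$ has the same area as $S$. The symplectic neighborhood theorem identifies a neighborhood of $S$ with $N=\{r\leq r_3\}\subset (Z_0,\omega_Z+s\eta_Z)$ for some $r_3>0$. Extend the complex structure of $N$ to an $\omega'$-tame structure $J_0$ on $X$. Fix $0<r_1<r_2<r_3$ and a function $g$ with $g'>0$, such that $g(x)=x$ for $x\leq r_2^2$ and $g(x)=x+s$ near $r_3^2$. Let $\omega_0$ equal $\omega'$ outside $N$, and
\[
\omega_0=d(g(r^2)\theta)=g'(r^2)\,d(r^2)\wedge\theta+g(r^2)\,p^*\mu
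\]
on $N\setminus C$. It equals $\omega_Z$ on $\{r\leq r_2\}$, so it extends over $C$. It tames $J_0$ away from $C$.

\emph{The family.} Let $R=\{r_1\leq r\leq r_2\}\subset Z_0$. For $t$ in a small ball $\Delta$, parallel transport for $\omega_Z$ along rays gives symplectic embeddings $\Phi_t:R\to Z_t=f^{-1}(t)$. Form $X_t$ by gluing $X\setminus\{r<r_1\}$, via $\Phi_t$, to the compact part of $Z_t$ bounded by $\Phi_t(\{r=r_2\})$. The forms $\omega_0$ and $\omega_Z$ glue to a closed form $\omega_t$. Since $H^2(R)=0$, we can write $\Phi_t^*\eta_Z=d\beta_t$ smoothly in $t$. Cutting off $\beta_t$ across $R$ extends $\eta_Z$ to a closed form $\eta_t$ which vanishes on the outer part.

We have $H_2(X;\R)=H_2(X\setminus N;\R)\oplus\R[C]$, and the periods of $\omega_t$ and $\eta_t$ on both summands are independent of $t$. Extend $J_0$ to a family $J_t$ which is induced from $Z$ near $C$ and is $\omega_t$-tame away from $C$. Then (i) and (ii) hold. Condition (iii) holds near $C$ because $\omega_Z+\delta\eta_Z$ is K\"ahler, and elsewhere by compactness.

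Finally, trivialize the family smoothly and let $\omega=\omega_{t_0}$ for some $t_0\in\partial\Delta$. Deform $\omega$ to $\omega_{t_0}+\delta\eta_{t_0}$, and then to $\omega_0+\delta\eta_0$. The last form and $\omega'$ both tame $J_0$, so the segment between them consists of symplectic forms.
\end{proof}

\section{The determinantal family}

Fix $m\geq 3$ and $d\geq 2$. Let $M=(f_l,g_l)_{1\leq l\leq m}$ be a $2\times m$ matrix of homogeneous polynomials of degree $d$ on $\CP^{m+1}$. Define
\[
X_M=\{([p:q],x)\in\CP^1\times\CP^{m+1}\mid qf_l(x)=pg_l(x)\text{ for all }l\}.
\]
Let $h_1,h_2$ be the hyperplane classes of the two factors. Let $U$ be the set of $M$ such that $X_M$ is cut out transversely and $M(x)\neq 0$ for all $x$. By Bertini's theorem and the inequality $2m>m+1$, this is a nonempty Zariski open set.

Near a point where $M(x)\neq 0$, the ratio $[p:q]$ is a regular function of $x$. So for $M\in U$ the second projection embeds $X_M$, and its image is the surface $X_{m,d}$ of the introduction. The Fubini-Study form of $\CP^{m+1}$ makes $\{X_M\}_{M\in U}$ a symplectic bundle. Fix a generic $M_*\in U$ and call its fiber $(X,\omega)$.

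\begin{lem}\label{lem: basic}
The surface $X$ is simply-connected, its canonical class is ample, and $p_g(X)>0$. The symplectic manifold $(X,\omega)$ is minimal and is not rational or ruled.
\end{lem}
\begin{proof}
The surface is a complete intersection of $m$ very ample divisors of class $h_1+dh_2$. So it is simply-connected by the Lefschetz theorem. By adjunction,
\[
K_X=(m-2)h_1+(md-m-2)h_2 .
\]
Both coefficients are positive, so $K_X$ is very ample and $p_g>0$. Hence $b_2^+>1$, and $X$ is not rational or ruled. The class of a symplectic exceptional sphere is represented by a stable map for every tame almost complex structure, including the integrable one. It pairs negatively with $K_X$, which contradicts ampleness.
\end{proof}

\begin{lem}\label{lem: det family}
There is a contraction family of type $m$ whose fibers over $t\neq0$ are surfaces $X_{M_t}$ with $M_t\in U$. The forms $\omega_t$ and $\eta_t$ are pulled back from $\CP^{m+1}$ and $\CP^1$ and represent $h_2$ and $h_1$. The vanishing class satisfies $h_1(e)=1$ and $h_2(e)=0$.
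\end{lem}
\begin{proof}
Take affine coordinates $z_0,\dots,z_m$ centered at a point $o\in\CP^{m+1}$. Let $\phi$ be the polynomial of degree $d$ which equals $1$ in this chart. Let $\mathcal A$ be the affine space of matrices with
\[
f_l=z_{l-1}+O(|z|^2),\qquad g_l=z_l+O(|z|^2),
\]
and put $C=\CP^1\times\{o\}$. Since $d\geq 2$, evaluation at any point $x\neq o$ maps $\mathcal A$ onto $\C^{2m}$. So a generic $M_0\in\mathcal A$ vanishes only at $o$, and by Sard's theorem $X_{M_0}$ is cut out transversely away from $C$. It is also cut out transversely along $C$, because the forms $q\,dz_{l-1}-p\,dz_l$ are linearly independent for every $[p:q]$.

Let $M_t$ be obtained from $M_0$ by replacing $g_l$ with $g_l+t_l\phi$ for $1\leq l\leq m-1$. For $t$ in a small ball $\Delta$, the surfaces $X_{M_t}$ form a smooth holomorphic family $\cX$. The map $(z,t)\mapsto M_t(z)\in\C^{2m}$ has invertible derivative at the origin. So after shrinking $\Delta$, the only zero of $M_t(x)$ is $(x,t)=(o,0)$. This shows that $M_t\in U$ for $t\neq 0$, and gives (ii).

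The entries of $M_t(z)$ are local coordinates on $\CP^{m+1}\times\Delta$. In these coordinates, the normal bundle of $C$ in $\cX$ is the direct sum of $m$ copies of the kernel of $(q,-p):\cO^{\oplus 2}\to\cO(1)$. That kernel is $\cO(-1)$, which gives (i). The forms $\omega_t+\delta\eta_t$ are K\"ahler, which gives (iii). The last claim holds because $C=\CP^1\times\{o\}$.
\end{proof}

Symplectic parallel transport along a path in $U$ from $M_{t_0}$ to $M_*$ gives a marking of this family. For all such markings the auxiliary class is $h_1$. The vanishing classes form an orbit of the monodromy group $\Gamma$, the image of $\pi_1(U,M_*)$ in $\operatorname{Aut}(H_2(X))$.

\begin{lem}\label{lem: orbit}
The orbit $\Gamma\cdot e$ is infinite.
\end{lem}
\begin{proof}
We identify homology and cohomology by Poincar\'e duality. The first $m-1$ columns of $M_*$ define a smooth threefold $T$, and $X$ is a hyperplane section of $T$. By the Lefschetz theorem, $H^2(T)$ is spanned by $h_1$ and $h_2$. Let $\Gamma'$ be the monodromy group of the smooth hyperplane sections obtained by varying the last column. Those lying in $U$ form a nonempty Zariski open subset, so $\Gamma'\subset\Gamma$.

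We use the following facts from Lefschetz theory \cite[Chapters 2 and 3]{Voi}. There is an orthogonal decomposition $H^2(X)=H^2(T)\oplus V$. The space $V$ is spanned by the vanishing cycles, which have square $-2$ and are conjugate under $\Gamma'$ up to sign. The group $\Gamma'$ contains the reflections in these cycles. It follows that $V$ is an irreducible real representation of $\Gamma'$.

The intersection form on $V$ is indefinite, since $V\otimes\C$ contains $H^{2,0}(X)\neq 0$. Suppose $\Gamma'$ acted on $V$ through a finite group. Then it would preserve an inner product. Diagonalizing the intersection form with respect to this inner product would split $V$ into invariant positive and negative parts, which is impossible. A finite orbit of a nonzero vector would span $V$, and so would force the action to be finite. Hence every nonzero vector of $V$ has an infinite orbit.

It remains to check that $e\notin H^2(T)$. On $X$ we have
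\[
h_1^2=0,\qquad h_1h_2=d^m,\qquad h_2^2=md^{m-1}.
\]
If $e=xh_1+yh_2$, then $h_1(e)=1$ and $h_2(e)=0$ give $y=d^{-m}$ and $x=-md^{-m-1}$. Then $e\cdot e=x\neq -m$, because $d\geq 2$. This is a contradiction.
\end{proof}

\section{Linear independence of the monodromy classes}

\begin{thm}\label{thm: independence}
Let $(X,\omega)$ be a closed minimal symplectic 4-manifold which is not rational or ruled. Let $(Y,\omega_Y)$ be a sphere-free manifold of dimension $2n$, possibly a point. Let $\cX_1,\dots,\cX_r$ be marked contraction families for $(X,\omega)$, all of the same type $m\geq 3$ and with the same auxiliary class $\eta$. Suppose their vanishing classes $e_1,\dots,e_r$ are distinct. Then the images of their monodromy classes $\kappa_1,\dots,\kappa_r$ in $\pi_{2m-4}(\Symp(X\times Y))$ are linearly independent.
\end{thm}

\begin{proof}
Put $F=X\times Y$, which is sphere-free by Lemma \ref{lem: sphere-free}. Suppose that $\sum n_l\kappa_l=0$ in $\pi_{2m-4}(\Symp(F))$. After renumbering, we may assume $n_1\neq 0$.

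\emph{Step 1: the closed family.} Choose $\sum|n_l|$ disjoint round balls of equal radius in $\C^k\subset B=(\CP^1)^k$. Over $|n_l|$ of them place the family $\cX_l\times Y$. If $n_l>0$, we identify each of these balls with $\Delta$ by a translation and a dilation. If $n_l<0$, we compose further with a fixed real reflection. Join the balls by thin tubes attached at the marked points, and extend the family over the tubes as a product, using the markings.

This gives a family over a ball, with fiberwise closed forms $\omega_b$ which are symplectic except over the centers of the round balls. Its restriction to the boundary is a symplectic bundle with clutching function $\sum n_l\kappa_l=0$. So the family extends to a bundle $P\to B$ which is the product $F\times (B\setminus\mathring D)$, with constant form $\omega\oplus\omega_Y$, outside a slightly larger ball $D$.

Fix a tame structure $J_Y$ on $Y$, and shrink each round ball slightly. We choose the following data.
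\begin{itemize}
\item Fiberwise almost complex structures $J_b$. They equal $J_t\oplus J_Y$ over the smaller balls, are $\omega_b$-tame elsewhere, and are constant with no holomorphic spheres outside $D$. They exist because the space of tame structures is contractible.
\item Fiberwise closed forms $\eta_b$ in the class $\eta$. They equal $\eta_t$ over the smaller balls and are constant outside $D$. They exist by a partition of unity on $B$, because all the families have the same auxiliary class.
\item A connection on $P$. Over each smaller ball of the $l$-th kind, it comes from one fixed smooth trivialization of $\cX_l$.
\end{itemize}
For small $\delta>0$, the form $\omega_b+\delta\eta_b$ tames $J_b$ for every $b$. This holds over the smaller balls by Definition \ref{defi: contraction}(iii), and elsewhere by compactness. With these forms, $P$ is a symplectic bundle with sphere-free fiber, trivial outside $D$. The data above define a fibered almost complex structure $J$ on $P$.

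\emph{Step 2: the count is local.} Consider a $J$-holomorphic genus zero stable map in the vertical class $e_1$. It lies in a fiber, and its area with respect to the unperturbed form $\omega_b$ is $\omega(e_1)=0$. By Definition \ref{defi: contraction}(ii), we have $\omega_b(v,J_bv)\geq 0$ everywhere, with strict inequality for $v\neq0$ away from the copies of $C\times Y$. So each nonconstant component lies in a copy of $C\times Y$, and has constant projection to $Y$.

Since the domain is connected, the stable map covers a single sphere $C\times\{y\}$, with some degree $s\geq 1$. Thus $e_1=se_l$ for some $l$. Both classes have square $-m$, so $s=1$ and hence $l=1$.

Therefore the stable maps in class $e_1$ are exactly the spheres $C\times\{y\}$ over the centers of the $|n_1|$ balls of the first kind. They are regular, by Lemma \ref{lem: regular} and because the $Y$-directions add a trivial summand to the normal bundle. The moduli space with one marked point consists of $|n_1|$ copies of $C\times Y$. These copies have isomorphic neighborhoods in $(P,J)$, so they all carry the same orientation.

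\emph{Step 3: comparison with the vanishing theorem.} Let
\[
a=\operatorname{PD}(e_1)+\nu[\omega]\in H^2(X),\qquad\text{where }\nu^2\int_X\omega^2=m .
\]
Since $\omega(e_1)=0$, we have $a^2=0$ and $a(e_1)=-m$. Pull $a$ back to $F$. Let $c$ be the $n$-th power of the canonical extension of $[\omega_Y]$ to $P$. By Step 2, (G2) and (G4),
\[
\langle a,a,a\cup c\rangle_{e_1}=m^2\langle a\cup c\rangle_{e_1}=\pm\, n_1m^3\int_Y\omega_Y^n\neq 0 .
\]
Since $k=m-1\geq 2$, this contradicts Theorem \ref{thm: vanishing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: determinantal}]
By Lemmas \ref{lem: det family} and \ref{lem: orbit}, the surface $(X_{m,d},\omega)$ has infinitely many marked contraction families of type $m$, with auxiliary class $h_1$ and distinct vanishing classes. By Lemma \ref{lem: basic}, we may apply Theorem \ref{thm: independence} with $Y$ a point. So the monodromy classes are linearly independent. They all vanish in $\pi_{2m-4}(\Diff(X_{m,d}))$.
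\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: homology}]
By the Milnor-Moore theorem \cite{MM}, the rational homology of a connected topological group is the universal enveloping algebra of its rational homotopy Lie algebra. By the Poincar\'e-Birkhoff-Witt theorem, the $l$-th powers of linearly independent elements of even degree are linearly independent in this algebra. Apply this to the classes of Theorem \ref{thm: determinantal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: sphere}]
Take the form $\omega$ and the family given by Proposition \ref{pro: from sphere}. Being minimal, and being rational or ruled, are preserved by deformation. By Theorem \ref{thm: independence} with $r=1$, the monodromy class has infinite order. It vanishes in $\pi_{2m-4}(\Diff(X))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: high}]
Let $Y\subset\CP^{n-1}$ be a very general hypersurface of degree $2n-3$. It has complex dimension $n-2\geq 2$, so it is simply-connected, and its canonical class is ample. It contains no rational curves by Clemens' theorem \cite{Cle}, so it is sphere-free. Let $M=X_{j+2,2}\times Y$, with the product of the Fubini-Study forms. Now apply Theorem \ref{thm: independence} to the families used in the proof of Theorem \ref{thm: determinantal}.
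\end{proof}

\begin{rmk}
The construction needs a class $e$ with $\omega(e)=0$ and $K_X\cdot e=m-2>0$. So it says nothing when $K_X$ is a real multiple of $[\omega]$, and in particular nothing about $K3$ surfaces. It also produces no classes of odd degree. Question \ref{ques} remains open for such symplectic forms.
\end{rmk}

\end{document}
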